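# Ergodic theory of quantum trajectories in infinite dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the conditional state of a monitored quantum system on a separable Hilbert space, allowing unbounded coefficients and imperfect detection. When the master equation has a unique stationary state, we classify all invariant measures of the trajectory. The ergodic ones correspond to the orbits of a compact group on the states of a *finite-dimensional* C\*-algebra. In continuous time, ergodicity of the master equation alone forces the law of the trajectory to converge. We also give a necessary and sufficient condition for filter stability, which extends the Maassen–Kümmerer purification theorem to infinite dimension. For heterodyne or inefficient homodyne detection, the trajectory has a unique invariant measure if and only if the master equation has a unique stationary state. A Lyapunov condition gives exponential rates, which we apply to the forced and damped oscillator of Mora and Rebolledo.

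## 1. Introduction

Mora and Rebolledo [MR] proved well-posedness of the stochastic Schrödinger equation

$$dX_t=\Big(G+\sum_k\big(v_kL_k-\tfrac12v_k^2\big)\Big)X_t\,dt+\sum_k(L_k-v_k)X_t\,dB^k_t,\qquad v_k=\operatorname{Re}\langle X_t,L_kX_t\rangle, \tag{1}$$

with unbounded $G$ and $L_k$. They also gave criteria for the existence of an invariant measure. This leaves three questions. What are all the invariant measures? Does the law of the solution converge? Does the conditional state forget its initial value?

### 1.1 Previous results

In finite dimension, the following is known.

- For perfect detection, Maassen and Kümmerer [MK] showed that trajectories purify unless there is a dark subspace; see also [BP].
- Benoist, Fraas, Pautrat and Pellegrini [BFPP1, BFPP2] proved uniqueness and exponential convergence, assuming purification and a unique stationary state.
- Benoist, Pellegrini and Szczepanek [BPS] classified the invariant measures for irreducible perfect measurements in discrete time.
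- Amini, Benoist, Bompais and Pellegrini [ABBP] characterised stability for irreducible imperfect measurements in discrete time, and deduced uniqueness.

In infinite dimension there are results for particular models, such as the free particle [Ko] and the one-atom maser [BBP]. Girotti and Vitale [GV] showed that the Maassen–Kümmerer theorem fails in general. They recovered it for systems exhausted by finite-dimensional invariant subspaces. To my knowledge, no general classification or convergence theorem was available.

For classical hidden Markov models, Chigansky and van Handel [CvH] characterised unique ergodicity of the filter on countable spaces. Van Handel [vH] proved stability for ergodic signals with nondegenerate observations.

### 1.2 Setting

Let $\mathfrak h$ be a separable Hilbert space, $\mathcal T$ its trace class with trace norm $\|\cdot\|$, and $\mathcal S$ the set of states (density operators). Time is discrete or continuous. In continuous time, almost sure limits are taken along rational times, which is no restriction for right-continuous paths.

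Let $(\Omega,\mathcal F_t,\mathbb P)$ be the canonical space of an i.i.d. sequence or of countably many independent Lévy processes. The shift $\theta_s$ gives the noise after time $s$.

A **measurement** is a family of linear maps $\Lambda_t:\mathcal T\to L^1(\mathcal F_t;\mathcal T)$, with $\Lambda_0=\mathrm{id}$, such that:

- $\Lambda_t$ is completely positive, and $\mathbb E\operatorname{tr}\Lambda_tA=\operatorname{tr}A$;
- $\Lambda^\omega_{s+t}A=\Lambda_t^{\theta_s\omega}(\Lambda_s^\omega A)$ almost surely, for jointly measurable versions;
- $t\mapsto\Lambda_tA$ is continuous in $L^1$.

This includes perfect and imperfect repeated measurements, and hidden Markov chains with countably many states.

For $\rho\in\mathcal S$, the martingale $Z_t^\rho=\operatorname{tr}\Lambda_t\rho$ is the density on $\mathcal F_t$ of the **record law** $\mathbb P_\rho$. Under $\mathbb P_\rho$, the **trajectory** $\rho_t=\Lambda_t\rho/Z_t^\rho$ is Markov, with semigroup
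$$P_tf(\rho)=\mathbb E[Z_t^\rho f(\rho_t)].$$
The **master semigroup** is $\Phi_t=\mathbb E\Lambda_t$. An invariant measure always means an invariant probability measure of $P_t$. Its barycentre is a stationary state of $\Phi$.

The measurement is **perfect** if $\Lambda_t|\psi\rangle\langle\phi|=|V_t\psi\rangle\langle V_t\phi|$ for isometries $V_t:\mathfrak h\to L^2(\mathcal F_t;\mathfrak h)$. In that case a subspace is **dark** if there are random scalars $\zeta_t$ such that $\langle V_t\psi,V_t\phi\rangle=\zeta_t\langle\psi,\phi\rangle$ almost surely, for all $t$ and all $\psi,\phi$ in the subspace.

**The diffusive model.** Assume Hypothesis 1 of [MR], with reference operator $C$. We use only the following facts [MR, equation (2), Theorem 2, Remark 2].

- $G$ and $(L_k)_k$ are bounded from $\operatorname{Dom}C$, with its graph norm, to $\mathfrak h$ and $\ell^2(\mathfrak h)$ respectively.
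- $2\operatorname{Re}\langle\psi,G\psi\rangle+\sum_k\|L_k\psi\|^2=0$ on $\operatorname{Dom}C$.
- For initial data in $L^2(\Omega;\operatorname{Dom}C)$, the equation $d\varphi=G\varphi\,dt+\sum_kL_k\varphi\,dW^k$ has a unique solution that is locally bounded in that space, and $\mathbb E\|\varphi_t\|^2$ is constant.

The solution maps therefore extend to isometries $V_t$, which form a cocycle. Given efficiencies $\eta_k\in[0,1]$ and independent Brownian motions $W'^k$, put
$$Y^k=\sqrt{\eta_k}\,W^k+\sqrt{1-\eta_k}\,W'^k,\qquad \Lambda_t|\psi\rangle\langle\phi|=\mathbb E\big[\,|V_t\psi\rangle\langle V_t\phi|\ \big|\ Y\big].$$
This is a measurement with record $Y$. If all $\eta_k=1$, it is perfect, and the trajectory started at $|X_0\rangle\langle X_0|$ has the law of $|X_t\rangle\langle X_t|$ [MR, Proposition 1].

Discarding the phase of $X_t$ is necessary for uniqueness. For a purely damped oscillator, every unit multiple of the vacuum is a fixed point of (1).

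### 1.3 Results

We use two conditions, both on the master semigroup alone.

**(T)** For every state $\rho$, the averages $T^{-1}\int_0^T\Phi_t\rho\,dt$, $T\ge1$, form a relatively compact set. In discrete time, integrals are sums.

**(E)** Condition (T) holds, and $\Phi$ has exactly one stationary state $\sigma$.

Condition (T) always holds after restriction to the support of a stationary state (Section 2). Hence the description of invariant measures below applies whenever the stationary state is unique.

A finite-dimensional C\*-algebra $\mathcal N=\bigoplus_iM_{r_i}$ carries the standard trace $\operatorname{Tr}$. Write $\mathcal S(\mathcal N)$ for its positive elements of trace one.

**Theorem 1 (classification and convergence).** *Assume (E). There exist*

- *a finite-dimensional C\*-algebra $\mathcal N$,*
- *a compact group $K$ of automorphisms of $\mathcal N$ that fixes only the scalars,*
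- *a random completely positive, trace-preserving map $J:\mathcal N\to\mathcal T$, isometric for the trace norms on self-adjoint elements,*

*with the following properties.*

1. *The ergodic invariant measures are exactly the laws $\nu_c$ of $Jc$, for $c\in\mathcal S(\mathcal N)$. We have $\nu_c=\nu_{c'}$ if and only if $c'\in Kc$. In particular, the invariant measure is unique if and only if $\mathcal N=\mathbb C$.*
2. *If the measurement is perfect, then $\mathcal N=M_r$, where $r<\infty$ is the largest dimension of a dark subspace. The measure $\nu_c$ is carried by pure states if and only if $c$ is pure.*
3. *In continuous time, $\Phi_t\rho\to\sigma$ for every state $\rho$, and $\mu P_t$ converges weakly to an invariant measure for every initial law $\mu$.*

Thus the ergodic invariant measures of (1), on rays, are indexed by $\mathbb{CP}^{r-1}/K$. The relaxation $\Phi_t\rho\to\sigma$ is a by-product; compare [FG] for irreducible semigroups.

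Call the measurement **stable** if $\|\rho_t-\rho'_t\|\to0$ holds $\mathbb P_\rho$-almost surely whenever $\mathbb P_\rho\ll\mathbb P_{\rho'}$. Here both trajectories use the same record. Absolute continuity holds, for example, if $\rho'$ is faithful.

A **dark pair** is a pair of states such that $\mathbb P_\rho=\mathbb P_{\rho'}$ and, for every $t$, the operators $\Lambda_t\rho$ and $\Lambda_t\rho'$ almost surely have orthogonal supports.

**Theorem 2 (stability and purification).** *Under (T), the following are equivalent.*

- *(a) There is no dark pair.*
- *(b) The measurement is stable.*
- *(c) The barycentre map is a bijection from invariant measures to stationary states.*

*For a perfect measurement, they are also equivalent to each of the following.*

- *(d) There is no two-dimensional dark subspace.*
- *(e) For every $\rho$, $\operatorname{tr}\rho_t^2\to1$ holds $\mathbb P_\rho$-almost surely.*

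The counterexample of [GV] shows that (T) cannot be dropped. The hypothesis of their positive result implies (T).

In the diffusive model, a **heterodyne pair** is a pair of channels with $L_{k'}=iL_k$. The quantum state diffusion equation of [GP] is equation (1) with all channels so paired.

**Theorem 3 (heterodyne or inefficient detection).** *In the diffusive model, suppose that the channels with $\eta_k=1$, if any, split into heterodyne pairs. Then the trajectory has exactly one invariant measure $\nu$ if and only if $\Phi$ has exactly one stationary state. Under (E), the measurement is stable and $\mu P_t\to\nu$ for every initial law $\mu$.*

Some condition on the channels is needed. Let $L_1,L_2,L_3$ be $i$ times the spin-1 matrices, let $G=-\frac12\sum L_k^*L_k$, and detect perfectly. The stationary state is unique, but every rotation orbit carries an invariant measure.

For rates we use a Lyapunov condition.

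**(L)** There are a self-adjoint $U\ge1$ with compact inverse and constants $\gamma,b>0$ such that $\operatorname{tr}(U\Phi_t\rho)\le e^{-\gamma t}\operatorname{tr}(U\rho)+b$ for all states $\rho$ and all $t$.

Let $\mathsf W_1$ be the Wasserstein distance associated with the trace norm.

**Theorem 4 (exponential rates).** *Assume (L) and that there is no dark pair. There are $\kappa,\lambda>0$ such that the following hold.*

1. *If $\rho\le n\rho'$, then $\mathbb E_\rho\|\rho_t-\rho_t'\|\le\kappa e^{-\lambda t}\sqrt{n\operatorname{tr}(U\rho)\operatorname{tr}(U\rho')}$.*
2. *If time is continuous and the stationary state is unique, then the unique invariant measure satisfies $\mathsf W_1(\delta_\rho P_t,\nu)\le\kappa e^{-\lambda t}\sqrt{\operatorname{tr}(U\rho)}$.*

Finally, consider the model problem of [MR, Example 1]. On $\ell^2(\mathbb Z_+)$, with $N=a^\dagger a$, take $G=-iH-\frac12\sum L_k^*L_k$, where
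$$H=i\beta_1(a^\dagger-a)+\beta_2N+\beta_3a^{\dagger2}a^2,$$
$$(L_1,\dots,L_6)=(\alpha_1a,\ \alpha_2a^\dagger,\ \alpha_3N,\ \alpha_4a^2,\ \alpha_5a^{\dagger2},\ \alpha_6N^2).$$

**Theorem 5.** *Suppose that $(\alpha_1,\alpha_2)\ne(0,0)$. Suppose also that either $|\alpha_4|>|\alpha_5|$, or $\alpha_4=\alpha_5=0$ and $|\alpha_1|>|\alpha_2|$. Then (1) has a unique invariant measure on rays, every mixed state purifies, and both conclusions of Theorem 4 hold with $U=z^N$ for some $z>1$.*

**Method.** We run several stationary trajectories on one record. Stationarity turns the contraction of the trace norm into an exact isometry. Tightness then bounds the number of linearly independent stationary trajectories, and a maximal family yields $\mathcal N$.

Several tools are borrowed. The use of barycentres goes back to Kunita [Ku]. Obtaining a compact group from self-joinings follows an idea of Veech [Ve]. Equicontinuity is used in [BPS], and exterior products in [BFPP1]. The last step of Section 6 is in the spirit of the weak Harris theorem [HMS].

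## 2. Joinings

### 2.1 Preliminaries

For self-adjoint $A\in\mathcal T$ and a projection $p$,
$$\mathbb E\|\Lambda_tA\|\le\|A\|,\qquad \|A-pAp\|\le2\big(\|A\|\operatorname{tr}((1-p)|A|)\big)^{1/2}. \tag{2}$$
The first inequality follows from $A=A_+-A_-$. The second follows from $A-pAp=(1-p)A+pA(1-p)$ and Cauchy–Schwarz. It shows that a set of states is relatively compact exactly when $\operatorname{tr}\rho(1-p)$ can be made uniformly small with $p$ of finite rank.

States dominated by multiples of a state $\tau$ are dense among the states supported in $\operatorname{supp}\tau$. Together with (2), this has two consequences.

- If $\operatorname{supp}\rho\subset\operatorname{supp}\tau$, then $\mathbb P_\rho\ll\mathbb P_\tau$.
- If $\tau$ is stationary, then $\Lambda$ restricts to $\operatorname{supp}\tau$, and (T) holds there. Indeed, $\rho\le n\tau$ implies $\Phi_t\rho\le n\tau$.

Since $Z_t^\rho\|\rho_t-\rho'_t\|\le2\|\Lambda_t(\rho-\rho')\|$, we also have
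$$\operatorname{Lip}(P_tf)\le\|f\|_\infty+2\operatorname{Lip}(f)\qquad\text{for all }t. \tag{3}$$

Let $\mathcal D_n\subset\mathcal S^n$ be the closed set of tuples $x=(x^1,\dots,x^n)$ whose coordinates have the same record law. Denote this law by $\mathbb P_x$ and its density by $Z_t^x$. By the cocycle property, $x_t=\Lambda_tx/Z_t^x$ stays in $\mathcal D_n$ and is Markov under $\mathbb P_x$. We again write $P_t$ for its semigroup.

For bounded continuous $F$, the function $P_tF(x)$ is continuous in $(t,x)$. This is because $\Lambda_tx$ is $L^1$-continuous, and $Z_t^xF(x_t)$ is a continuous function of $\Lambda_tx$ with linear growth.

A **joining of order $n$** is an invariant probability measure on $\mathcal D_n$.

**Lemma 1.** *Under (T), the time averages of $\mu P_t$ are tight for every probability $\mu$ on $\mathcal D_n$. Their limit points as $T\to\infty$ are joinings.*

*Proof.* It suffices to prove tightness for one coordinate. By (T), the barycentres of the averages form a relatively compact set. Choose finite-rank projections $p_j$ such that all these barycentres give mass at most $\varepsilon4^{-j}$ to $1-p_j$. The compact set
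$$\{\rho:\operatorname{tr}\rho(1-p_j)\le2^{-j}\text{ for all }j\ge1\}$$
then has measure at least $1-\varepsilon$ under every average. Invariance of the limit points is the Krylov–Bogolyubov argument. ∎

### 2.2 Rigidity

Fix a joining $m$. Identities in this subsection hold for each $t$, for $m$-almost every $x$, almost surely.

A function $\phi$ is **conserved** if $\phi(x_t)=\phi(x)$ under $\mathbb P_x$. Every bounded $\phi$ with $P_t\phi\le\phi$ is conserved. Indeed, invariance gives $P_t\phi=\phi$ almost everywhere, and then
$$\int\mathbb E_x(\phi(x_t)-\phi(x))^2\,m(dx)=0.$$

An operator-valued function $B$ is **covariant** if $\Lambda_tB(x)=Z_t^xB(x_t)$ under $\mathbb P$. On matrices over $\mathcal T$, the map $\Lambda_t$ acts entrywise.

**Lemma 2.**

*(a) Let $B$ be bounded and covariant, with positive values in $\mathcal T$. Appending to $x$ the coordinate $B(x)/\operatorname{tr}B(x)$, or $x^1$ where $B(x)=0$, gives a joining.*

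*(b) Let $a_1,\dots,a_n$ be Hermitian matrices of the same size, and put $A(x)=\sum_ia_i\otimes x^i$. Then $A(x)_+$ and $A(x)_-$ are covariant, and their traces are conserved.*

*Proof.* (a) Covariance gives $P_t(\operatorname{tr}B)=\operatorname{tr}B$, so $\operatorname{tr}B$ is conserved. Hence $\operatorname{tr}\Lambda_tB(x)=Z_t^x\operatorname{tr}B(x)$. By continuity in $t$, one null set of $x$ serves for all $t$. The new coordinate therefore has record law $\mathbb P_x$ and evolves as a trajectory.

(b) Suppose $D=D'-D''$ with $D',D''\ge0$. Then $\operatorname{tr}D_+\le\operatorname{tr}D'$, with equality only if $D'=D_+$. To see this, take the trace against the support projection of $D_+$.

Put $\phi(x)=\operatorname{tr}A(x)_+$. Complete positivity gives
$$Z_t^x\phi(x_t)=\operatorname{tr}(\Lambda_tA(x))_+\le\operatorname{tr}\Lambda_t(A(x)_+).$$
Taking expectations gives $P_t\phi\le\phi$. So $\phi$ is conserved, and the displayed inequality is almost surely an equality. Hence $\Lambda_t(A(x)_+)=(\Lambda_tA(x))_+=Z_t^xA(x_t)_+$. The same argument applies to $-A$. ∎

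### 2.3 Joining over the record

On $\mathcal D_n\times\mathcal D_{n'}$, define the sub-Markov semigroup
$$R_tF(x,y)=\mathbb E\Big[\sqrt{Z_t^xZ_t^y}\,F(x_t,y_t)\Big].$$
It has the same continuity properties as $P_t$. We have $R_t1(x,y)=1$ only if $Z_t^x=Z_t^y$ almost surely. So a finite $R$-invariant measure is carried by $\mathcal D_{n+n'}$, where $R_t=P_t$. It is therefore a multiple of a joining.

Let $m,m'$ be joinings whose first coordinates have the same barycentre $\sigma$. Put $\ell_t^x=Z_t^x/Z_t^\sigma$ and
$$m_t(F)=\iint\mathbb E_\sigma\big[\ell_t^x\ell_t^y\,F(x_t,y_t)\big]\,m(dx)\,m'(dy). \tag{4}$$

**Lemma 3.** *Each $m_t$ has marginals $m$ and $m'$. Every limit point of the time averages of $m_t$ is a joining with these marginals.*

*Proof.* By linearity, $\int\ell_t^x\,m(dx)=\int\ell_t^y\,m'(dy)=1$. For almost every $x$, the state $x^1$ is supported in $\operatorname{supp}\sigma$. Thus $\mathbb P_x\ll\mathbb P_\sigma$, and the densities $\ell_t^x$ converge in $L^1(\mathbb P_\sigma)$. The same holds for $y$. This gives the marginals, and hence tightness.

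By the cocycle property,
$$m_t(R_sF)=\iint\mathbb E_\sigma\Big[\sqrt{(\ell_t^x\ell_{t+s}^y)(\ell_{t+s}^x\ell_t^y)}\;F(x_{t+s},y_{t+s})\Big]\,dm\,dm'.$$
A geometric mean lies between its two terms. So, for $|F|\le1$,
$$|m_t(R_sF)-m_{t+s}(F)|\le\int\mathbb E_\sigma|\ell^x_{t+s}-\ell^x_t|\,dm+\int\mathbb E_\sigma|\ell^y_{t+s}-\ell^y_t|\,dm'.$$
The right side tends to zero as $t\to\infty$. The limit points are therefore $R$-invariant. ∎

Because the marginals are fixed, convergence to such a limit point also holds on products $f(x)g(y)$ of bounded Borel functions. This follows by approximating $f$ and $g$ in $L^1$ by continuous functions.

## 3. Proof of Theorem 1

Under (E), every coordinate of every joining has barycentre $\sigma$. For $x\in\mathcal D_d$ and $c\in\mathbb C^d$, write $J_xc=\sum_ic_ix^i$.

### Step 1. A bound on the dimension

Let $m$ be an ergodic joining of order $d$. By Lemma 2(b), the seminorm $c\mapsto\|J_xc\|$ on $\mathbb R^d$ is the same for almost all $x$. Suppose it is a norm, so that the coordinates are linearly independent.

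For $c$ in its unit ball, $|J_xc|$ is covariant. Its mean is therefore fixed by $\Phi$, and so is at most $\sigma$. Choose a projection $p$ of finite rank $k$ with $\operatorname{tr}\sigma(1-p)\le2^{-10}$. By (2),
$$\int\|J_xc-p(J_xc)p\|\,m(dx)\le\tfrac1{16}.$$

By volume comparison, the unit ball contains $2^d$ points at mutual distances at least $1/2$. For each of them, the integrand is at most $1/8$ with probability at least $1/2$. So for some typical $x$, at least $2^{d-1}$ of these points have error at most $1/8$.

Their compressions $p(J_xc)p$ are $1/4$-separated. They lie in the unit ball of a real space of dimension $k^2$. A second volume comparison gives
$$2^{d-1}\le9^{k^2}.$$

Ergodic joinings of order one exist, by Lemma 1 and ergodic decomposition. We now fix an ergodic joining $m$ with linearly independent coordinates and with $d$ **maximal**. By ergodic decomposition, every joining of larger order has almost surely dependent coordinates. This yields:

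> **(M)** If $(x,y)$ is distributed according to a joining and $x\sim m$, then $y^j=J_xc_j$ for unique random vectors $c_j\in\mathbb R^d$. The family $(c_j)$ is independent of $x$.

To see the independence, note that the $c_j$ are conserved, by linearity. Conditioning on an event of positive probability defined by them gives another joining. Its $x$-marginal is invariant and absolutely continuous with respect to the ergodic measure $m$, so it equals $m$.

### Step 2. The algebra

Let $\mathcal E_x=J_x\mathbb C^d$. Apply Lemma 2(b) with $3\times3$ matrices. For $v\in\mathbb C^3$, the operators $\langle v|A(x)_\pm|v\rangle$ are positive and covariant. By Lemma 2(a) and (M), they lie in $\mathcal E_x$.

Use polarisation and a countable dense set of coefficients $a_i$. We find that, for almost every $x$, the space $\mathcal E=\mathcal E_x$ has this property:

$$\text{the absolute value of every self-adjoint element of }M_3(\mathcal E)\text{ lies in }M_3(\mathcal E).$$

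Fix such an $x$. For $A,B\in\mathcal E$, the upper left entry of the absolute value of
$$\begin{pmatrix}0&A^*&B^*\\A&0&0\\B&0&0\end{pmatrix}$$
is $(A^*A+B^*B)^{1/2}$. Hence $Q=\{A^2:A\in\mathcal E,\ A\ge0\}$ is a convex cone that contains every $A^*A$ with $A\in\mathcal E$.

Being convex, $Q$ has nonempty interior in its finite-dimensional real span. It also lies in a polynomial image of $\mathbb R^d$. That span therefore has dimension at most $d$. By polarisation, the complex span of all products $AB$, with $A,B\in\mathcal E$, has dimension at most $d$.

Put $u=\sum_ix^i$ and work on $\operatorname{supp}u$, where $u$ is injective with dense range. Both $u\mathcal E$ and $\mathcal Eu$ have dimension $d$. Thus
$$u\mathcal E=\mathcal Eu=\operatorname{span}(\mathcal E\mathcal E).$$
Since $0\le x^i\le u$, we can write $\mathcal E=u^{1/2}\mathcal N_xu^{1/2}$, where $\mathcal N_x$ is a self-adjoint space of bounded operators containing $1$. Cancelling the outer factors $u^{1/2}$ gives $u\mathcal N_x=\mathcal N_xu$ and $\mathcal N_xu\mathcal N_x\subset u\mathcal N_x$. Therefore $u\mathcal N_x\mathcal N_x\subset u\mathcal N_x$, and $\mathcal N_x$ is a C\*-algebra.

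Write $\operatorname{tr}(ua)=\operatorname{Tr}(wa)$ for $a\in\mathcal N_x$, with $w\in\mathcal N_x$ positive and invertible. Put $T_x=u^{1/2}w^{-1/2}$. Then $a\mapsto T_xaT_x^*$ is a trace-preserving bijection from $\mathcal N_x$ to $\mathcal E_x$. It is a complete order isomorphism, meaning that it and its inverse are completely positive.

By Lemma 2(b) and ergodicity, the cones $\{(a_i):\sum a_i\otimes x^i\ge0\}$ are the same for almost all $x$. The functional $\operatorname{tr}J_xc=\sum c_i$ does not depend on $x$. Use one typical point $x_0$ to identify $\mathbb C^d$ with $\mathcal N:=\mathcal N_{x_0}$.

For almost every $x$, the map $J_x:\mathcal N\to\mathcal E_x$ is then a trace-preserving complete order isomorphism. It is isometric on self-adjoint elements, because both spaces are closed under taking positive and negative parts. We set $J=J_x$ with $x\sim m$.

We will use a standard fact: a trace-preserving complete order isomorphism between finite-dimensional C\*-algebras is a \*-isomorphism. Indeed, its adjoint is unital, and is multiplicative by the Schwarz inequality applied to it and to its inverse. A \*-isomorphism preserves $\operatorname{Tr}$, so its adjoint is its inverse. In particular,
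$$J_xa=T_x\,\pi_x(a)\,T_x^* \tag{5}$$
for a faithful representation $\pi_x$ of $\mathcal N$.

### Step 3. The group and the classification

For $g\in\operatorname{Aut}\mathcal N$, define the tuple $xg$ by $J_{xg}=J_x\circ g$. This action commutes with the dynamics. Let $K$ be the closed subgroup of those $g$ that preserve $m$.

> **(G)** In every joining $(x,y)$ of $m$ with itself, $y=xg$ for a random $g\in K$ that is independent of $x$.

Indeed, (M) gives $J_y=J_xg$ with $g$ linear and independent of $x$. By Step 2, $g$ is an automorphism. By symmetry, $g$ is also independent of $y$. Given $g$, both $x$ and $xg$ therefore have law $m$, so $g\in K$.

Each $\nu_c$ is a factor of $m$, and hence is ergodic. Any invariant measure can be joined with $m$ by Lemma 3. By (M), it is then a mixture of the measures $\nu_c$. So these are all the ergodic measures.

Clearly $\nu_{gc}=\nu_c$ for $g\in K$. Conversely, suppose $\nu_c=\nu_{c'}$. Couple $x,y\sim m$ so that $J_xc=J_yc'$. This relation forces $(x,y)\in\mathcal D_{2d}$. It is closed and preserved by the dynamics. Lemma 1 gives a joining with the same marginals that satisfies the same relation. By (G), $c=gc'$ for some $g\in K$.

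The normalised identity is fixed by $K$. Hence there is a single orbit only when $\mathcal N=\mathbb C$.

It remains to show that $K$ fixes only scalars. Let $a$ be self-adjoint, traceless and $K$-fixed. Then $\int J_xa\,dm=(\operatorname{Tr}a)\sigma=0$. Applying $\Lambda_t$ gives $\int Z_t^xJ_{x_t}a\,dm=0$.

Take $m'=m$ in (4) and $F(x,y)=\operatorname{tr}\big((J_xa)(J_ya)\big)$. We obtain $m_t(F)=0$ for all $t$. Under the limiting joining of Lemma 3, (G) gives $F=\operatorname{tr}\big((J_xa)^2\big)$. Hence $a=0$. This proves part 1.

### Step 4. Perfect measurements

The pure states form a closed invariant set. By Lemma 1, they carry an invariant measure, and so they carry some $\nu_c$.

By (5), $J_xa$ and $\pi_x(a)$ have the same rank. Thus $c$ is a minimal projection, and its block has multiplicity one in $\pi_x$ for almost every $x$. The same holds for each $gc$ with $g\in K$. Since $K$ fixes only scalars, it permutes the blocks transitively. All blocks therefore have multiplicity one. It follows that $J_x$ preserves rank, and in particular purity.

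Let $r=\operatorname{Tr}1$, and choose orthogonal minimal projections $q_1,\dots,q_r$. The states $J_xq_i$ are pure, pairwise orthogonal, and have the same record law. Their trajectories $J_{x_t}q_i$ remain orthogonal. So their supports span a dark subspace of dimension $r$.

Conversely, take a dark subspace of finite dimension $k$, and $k^2$ linearly independent states supported in it. They have the same record law, and the dynamics preserves the norm of each of their linear combinations. Lemma 1 gives a joining of order $k^2$ with linearly independent coordinates. Hence
$$k^2\le d=\sum_ir_i^2\le r^2.$$
So $r$ is the largest dimension of a dark subspace. Taking $k=r$ shows that there is a single block. This proves part 2.

### Step 5. Convergence in continuous time

**Every continuous character of $K$ has finite order.** The group $K$ is a compact Lie group. A character of infinite order would have nonzero differential. The Lie algebra would then contain a nonzero $\operatorname{Ad}K$-invariant element. This element is a derivation $i[h,\cdot]$, with a unique self-adjoint $h$ that is traceless on each block. By uniqueness, $h$ is $K$-fixed. So $h=0$, a contradiction.

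Assume for the moment the following condition.

> **(A)** If $B\in\mathcal T$ and $\Phi_tB=e^{-i\lambda t}B$ for all $t$, with $\lambda\ne0$ real, then $\operatorname{tr}\Lambda_tB=0$ almost surely for all $t$.

**There are no oscillating eigenfunctions.** Suppose $P_tf=e^{i\lambda t}f$ in $L^2(m)$, with $f\neq0$ and $\lambda\ne0$ real. Expanding the square shows that $f(x_t)=e^{i\lambda t}f(x)$ almost surely. By ergodicity, we may take $|f|=1$, and the eigenspace is one-dimensional.

Hence $f(xg)=\chi(g)f(x)$ for a continuous character $\chi$ of $K$. Replace $f$ by a suitable power. Then $f$ is $K$-invariant, and still $\lambda\ne0$.

The operator $B=\int f(x)x^1\,m(dx)$ satisfies $\Phi_tB=e^{-i\lambda t}B$. By (4) and (A),
$$m_t(f\otimes\bar f)=\mathbb E_\sigma\left|\frac{\operatorname{tr}\Lambda_tB}{Z_t^\sigma}\right|^2=0.$$
Under the limiting joining, however, (G) gives $f(x)\overline{f(y)}=1$ almost surely. This is a contradiction.

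**Convergence on the support of $\nu_c$.** We use the following form of the Jacobs–de Leeuw–Glicksberg theorem (see [Ei]). For a strongly continuous contraction semigroup on a separable Hilbert space, the orbit of a vector orthogonal to all eigenvectors with unimodular eigenvalues tends weakly to zero along some sequence $t_n\to\infty$.

Let $f$ be a real bounded Lipschitz function on $\mathcal S$. Apply the theorem to $x\mapsto f(J_xc)-\nu_c(f)$. It gives $P_{t_n}f\to\nu_c(f)$ weakly in $L^2(\nu_c)$. By (3), a subsequence converges pointwise, and hence in $L^1(\nu_c)$.

The norm $\|P_tf-\nu_c(f)\|_{L^1(\nu_c)}$ is nonincreasing in $t$, so it tends to zero. By (3) again, $P_tf\to\nu_c(f)$ at every point of $\operatorname{supp}\nu_c$.

**Convergence everywhere.** Put $h=\limsup_tP_tf-\liminf_tP_tf$. This function is nonnegative, bounded and Lipschitz. Its integral against every invariant measure is zero. By Fatou's lemma, $h\le P_sh$. Averaging in $s$ and using Lemma 1 gives $h=0$.

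Thus $\mu P_tf$ converges for every $\mu$ and every such $f$. Its limit is $\nu(f)$, where $\nu$ is any limit point of the time averages of $\mu P_t$. This proves weak convergence under (A).

**Verification of (A).** First apply everything above to the measurement $\Lambda=\Phi$, which records nothing. It satisfies (E). It also satisfies (A), because trace preservation forces $\operatorname{tr}B=0$. So the Dirac masses at $\Phi_t\rho$ converge to an invariant measure, which means that $\Phi_t\rho\to\sigma$.

It follows that $\Phi_tB\to(\operatorname{tr}B)\sigma$ for all $B\in\mathcal T$. Any $B$ as in (A) is therefore zero. Hence (A) holds for the original measurement too. ∎

## 4. Proof of Theorem 2

Consider the auxiliary statement:

> **(Δ)** Every joining of order two is carried by the diagonal.

**(a) ⇒ (Δ).** By Lemma 2, for almost every $x$ with $x^1\ne x^2$, the normalised operators $(x^1-x^2)_\pm$ form a dark pair.

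**(Δ) ⇒ (b).** Take any states $\rho,\rho'$. The time averages of $\delta_{(\rho,\rho')}R_t$ are tight, by Lemma 1 and Cauchy–Schwarz. Their limit points are $R$-invariant, and so are carried by the diagonal. Hence
$$\liminf_{t\to\infty}\ \mathbb E\Big[\sqrt{Z^\rho_tZ^{\rho'}_t}\,\|\rho_t-\rho'_t\|\Big]=0. \tag{6}$$

Put $\tau=(\rho+\rho')/2$, $\ell_t=Z_t^\rho/Z_t^\tau$ and $\ell'_t=Z_t^{\rho'}/Z_t^\tau$. The last two are nonnegative $\mathbb P_\tau$-martingales with sum $2$.

For real $a,a'$, the process $\|a\Lambda_t\rho-a'\Lambda_t\rho'\|/Z_t^\tau$ is a bounded $\mathbb P_\tau$-supermartingale. It is Lipschitz in $(a,a')$, uniformly in $t$. So almost surely it converges for all $(a,a')$ at once.

Substituting the convergent pair $(a,a')=(\ell_t',\ell_t)$ shows that $\ell_t\ell'_t\|\rho_t-\rho'_t\|$ converges almost surely. Since $\ell_t\ell_t'\le\sqrt{\ell_t\ell_t'}$, the limit is zero by (6). Therefore
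$$\|\rho_t-\rho_t'\|\to0\quad\text{almost everywhere for }\mathbb P_\rho\wedge\mathbb P_{\rho'}. \tag{7}$$
This implies (b).

**(b) ⇒ (a).** The trajectories of a dark pair stay at distance $2$.

**(Δ) ⇒ (c).** Lemma 1, started from a stationary state, gives an invariant measure with that barycentre. Two invariant measures with the same barycentre can be joined by Lemma 3. By (Δ), they are equal.

**(c) ⇒ (a).** Starting from a dark pair, Lemma 1 gives a joining with $\|x^1-x^2\|=2$. Consider the law of $(x^1+x^2)/2$ and the average of the two marginals. Both are invariant, and they have the same barycentre. They give different means to the strictly convex function $\operatorname{tr}\rho^2$, so (c) fails.

Now let the measurement be perfect.

**(b) ⇒ (e).** Write $\rho=\sum_ip_i\pi^i$, with $\pi^i$ pure and $p_i>0$. Then $\mathbb P_\rho=\sum_ip_i\mathbb P_{\pi^i}$. Under $\mathbb P_{\pi^i}$, stability shows that $\rho_t$ approaches the pure state $\pi_t^i$.

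**(e) ⇒ (d).** The normalised projection onto a dark plane has purity $1/2$ at all times.

**(d) ⇒ (b).** A dark pair of pure states spans a dark plane. If $x^1\neq x^2$ are pure, then $(x^1-x^2)_\pm$ have rank one. So (Δ) holds for joinings carried by pure states, and the proof of (7) applies to all pure initial pairs.

Decompose general states $\rho,\rho'$ into pure states $\pi^i$, and let $\tau=(\rho+\rho')/2$. Put $\ell_t^i=Z_t^{\pi^i}/Z_t^\tau$. By (7), $\mathbb P_\tau$-almost surely, any two trajectories $\pi_t^i$ with $\ell^i_\infty>0$ approach each other.

We have $\rho_t=\sum_ip_i(\ell_t^i/\ell_t)\pi_t^i$, and $\sum_ip_i\ell^i_\infty=\ell_\infty$ by additivity of Radon–Nikodym derivatives. So on $\{\ell_\infty>0\}$ the weights converge in $\ell^1$, by Scheffé's lemma. The same holds for $\rho'$. This gives (7) for $\rho,\rho'$. ∎

## 5. Proof of Theorem 3

Assume (E), and suppose that a dark pair exists. Take unit eigenvectors $\psi,\psi'$ of its two states, with positive eigenvalues. Fix $t$, and put $F=V_t\psi$ and $F'=V_t\psi'$.

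Let $W,\tilde W$ be two copies of the noise that are conditionally independent given $Y$. The Brownian motions $W^k$ and $\tilde W^k$ have correlation $\eta_k$. The orthogonality of $\Lambda_t|\psi\rangle\langle\psi|$ and $\Lambda_t|\psi'\rangle\langle\psi'|$ says that
$$\langle F(W),F'(\tilde W)\rangle=0\quad\text{almost surely}. \tag{8}$$
We will show that the same orthogonality holds for independent noises.

Expand the noise on $[0,t]$ in the Haar basis. Each Haar function $h$ gives a real coordinate $\int h\,dW^k$ for each inefficient channel. It gives a complex coordinate $\int h\,(dW^k+i\,dW^{k'})$ for each perfectly detected heterodyne pair.

Enumerate all these coordinates as $\xi_1,\xi_2,\dots$, and define $\tilde\xi_j$ from $\tilde W$ in the same way. The pairs $(\xi_j,\tilde\xi_j)$ are independent. For a real coordinate, the pair has a strictly positive density on $\mathbb R^2$. For a complex coordinate, $\tilde\xi_j=\xi_j$.

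**Holomorphy in the complex coordinates.** Let $f_k$ be complex step functions, only finitely many of them nonzero. Let $e_s(f)$ be the stochastic exponential of $\sum_k\int f_k\,dW^k$.

For $\phi\in\operatorname{Dom}C$, the function $y(s)=\mathbb E[e_s(f)V_s\phi]$ is locally bounded in the graph norm. By Itô's formula it solves
$$y'=\Big(G+\sum_kf_kL_k\Big)y.$$
Every solution in this class satisfies
$$\frac d{ds}\|y\|^2=-\sum_k\|L_ky\|^2+2\operatorname{Re}\sum_kf_k\langle y,L_ky\rangle\le\sum_k|f_k|^2\|y\|^2,$$
so solutions are unique. For a heterodyne pair, $y$ therefore depends on $(f_k,f_{k'})$ only through $f_k+if_{k'}$. By density, this last statement holds for every $\phi\in\mathfrak h$.

Consider a complex coordinate $\xi$. If the corresponding Haar coefficients of $(f_k,f_{k'})$ are $(a,a')$, then its factor in $e_t(f)$ is
$$\exp(u\bar\xi+v\xi-2uv),\qquad u=\tfrac12(a+ia'),\quad v=\tfrac12(a-ia').$$
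The Taylor coefficients in $(u,v)$ are the complex Hermite polynomials, which form an orthogonal basis. Those of degree zero in $v$ are multiples of the powers of $\bar\xi$.

We have shown that $\mathbb E[e_t(f)F]$ does not depend on $v$. So the Hermite expansion of $F$ involves this coordinate only through powers of $\xi$. Hence $F$ is entire in any finite set of complex coordinates, for almost all values of the other coordinates. The same is true of $F'$.

**Decoupling.** Fix $n$, and fix typical values of all pairs $(\xi_j,\tilde\xi_j)$ with $j>n$. Write $(s,z)$ and $(\tilde s,\tilde z)$ for the real and complex coordinates among the first $n$.

By (8) and positivity of the densities, $\langle F(s,z),F'(\tilde s,z)\rangle=0$ for Lebesgue-almost all $(s,\tilde s,z)$. The function $\langle F(s,z),F'(\tilde s,\tilde z)\rangle$ is antiholomorphic in $z$ and holomorphic in $\tilde z$. It vanishes on the diagonal, so it vanishes identically.

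We may therefore integrate the two sets of first $n$ coordinates independently. Let $g,g'$ be bounded functions of finitely many coordinates. For all large $n$,
$$\Big\langle\,\mathbb E[gF\mid\xi_{>n}],\ \mathbb E[(g'F')(\tilde W)\mid\tilde\xi_{>n}]\,\Big\rangle=0\quad\text{almost surely}.$$
Let $n\to\infty$. Reverse martingale convergence and Kolmogorov's zero–one law give $\langle\mathbb E[gF],\mathbb E[g'F']\rangle=0$.

The vectors $\mathbb E[gF]$ are dense in the support of $\mathbb E|F\rangle\langle F|=\Phi_t|\psi\rangle\langle\psi|$, and likewise for $F'$. So $\Phi_t|\psi\rangle\langle\psi|$ and $\Phi_t|\psi'\rangle\langle\psi'|$ are orthogonal for every $t$. But both converge to $\sigma$, by Theorem 1. This contradiction shows that there is no dark pair. Theorems 1 and 2 now give all the claims made under (E).

If we know only that the stationary state is unique, we restrict to its support. There (E) holds, and every invariant measure is carried by states supported there. Conversely, every stationary state is the barycentre of an invariant measure, by Lemma 1 on its support. So a unique invariant measure implies a unique stationary state. ∎

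## 6. Proof of Theorem 4

Call $\operatorname{tr}(U\rho)$ the energy of $\rho$. Its sublevel sets are compact, and states of finite energy are dense. So (L) implies (T).

Every stationary state has energy at most $b$. To see this, approximate it by a state of finite energy, apply $\Phi_t$ for large $t$, and use lower semicontinuity of the energy.

Let $\mathcal B$ be the real Banach space of operators $A=U^{-1/2}A_0U^{-1/2}$ with $A_0\in\mathcal T$ self-adjoint, normed by $\|A\|_U=\|A_0\|$. For positive $A$, this norm is the energy. We have $\|A\|\le\|A\|_U$, and the unit ball of $\mathcal B$ is relatively compact in $\mathcal T$.

Put $M=1+b$. Splitting $A_0$ into its positive and negative parts gives
$$\mathbb E\|\Lambda_tA\|_U\le M\|A\|_U.$$

### Step 1. A two-norm inequality

For every $\varepsilon>0$ there are $T,R$ such that
$$\mathbb E\|\Lambda_TA\|_U\le\varepsilon\|A\|_U+MR\,\|A\|. \tag{9}$$

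Put $Q(\psi)=e^{-\gamma T}\|U^{1/2}\psi\|^2+b\|\psi\|^2$. By (L), $\mathbb E\big\|\Lambda_T|\psi\rangle\langle\psi|\big\|_U\le Q(\psi)$. Apply this to $s\psi\pm s^{-1}\phi$ and optimise over $s>0$:
$$\mathbb E\big\|\Lambda_T(|\psi\rangle\langle\phi|+|\phi\rangle\langle\psi|)\big\|_U\le2\sqrt{Q(\psi)Q(\phi)}.$$

Write $A=\sum_j\lambda_j|\psi_j\rangle\langle\psi_j|$, with $\|U^{1/2}\psi_j\|=1$ and $\sum_j|\lambda_j|=\|A\|_U$. Let $p=1_{\{U\le R\}}$. The difference $|\psi_j\rangle\langle\psi_j|-|p\psi_j\rangle\langle p\psi_j|$ is the self-adjoint part of $|(1-p)\psi_j\rangle\langle(1+p)\psi_j|$.

We have $Q((1-p)\psi_j)\le e^{-\gamma T}+b/R$ and $Q((1+p)\psi_j)\le4M$. Hence
$$\mathbb E\|\Lambda_T(A-pAp)\|_U\le2\sqrt{M(e^{-\gamma T}+b/R)}\;\|A\|_U.$$
Together with $\|pAp\|_U\le R\|A\|$, this proves (9).

### Step 2. Contraction of areas

For $A,B\in\mathcal B$, define
$$|A\wedge B|=\sup\{\alpha(A)\beta(B)-\alpha(B)\beta(A):\ \alpha,\beta\in\mathcal B^*,\ \|\alpha\|,\|\beta\|\le1\}.$$
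By Hahn–Banach,
$$\|A\|_U\operatorname{dist}_U(B,\mathbb RA)\le|A\wedge B|\le2\|A\|_U\operatorname{dist}_U(B,\mathbb RA). \tag{10}$$

Let $q_t$ be the supremum of $\mathbb E|\Lambda_tA\wedge\Lambda_tB|^{1/2}$ over $A,B$ in the unit ball. Then $q_t\le\sqrt2M$. Replacing $B$ by $B-sA$ and using (10) gives
$$\mathbb E|\Lambda_tA\wedge\Lambda_tB|^{1/2}\le q_t\,|A\wedge B|^{1/2}\qquad\text{for all }A,B\in\mathcal B. \tag{11}$$
In particular, $q_{s+t}\le q_sq_t$. We show that $q_t<1$ for some $t$.

Put $\delta(A,B)=\min_\vartheta\|A\cos\vartheta+B\sin\vartheta\|$, and fix a faithful state $\tau$. By Theorem 2 and linearity,
$$\mathbb E\|\Lambda_tA-(\operatorname{tr}\Lambda_tA)\tau_t\|\to0$$
along integer times, for every self-adjoint $A$. Choosing $\vartheta$ to cancel the traces gives $\mathbb E\,\delta(\Lambda_tA,\Lambda_tB)\to0$.

This expectation is 1-Lipschitz in each of $A$ and $B$ for the trace norm. By compactness, its supremum $\delta_t$ over the unit ball of $\mathcal B$ also tends to zero.

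Take $A,B$ in that ball. Rotate the pair $(\Lambda_tA,\Lambda_tB)$ to a pair $(A',B')$ with $\|B'\|=\delta(\Lambda_tA,\Lambda_tB)$. Rotation does not change the wedge. Both $\|A'\|_U$ and $\|B'\|_U$ are at most $S=\|\Lambda_tA\|_U+\|\Lambda_tB\|_U$, and $\mathbb ES\le2M$.

Evolve for a further time $T$. By (9) and two applications of Cauchy–Schwarz,
$$\mathbb E|\Lambda_{t+T}A\wedge\Lambda_{t+T}B|^{1/2}\le\mathbb E\sqrt{2MS\,(\varepsilon S+MR\|B'\|)}\le2M\sqrt{2M\varepsilon+MR\,\delta_t}.$$
Choose $\varepsilon$ small and then $t$ large. This gives $q_{t+T}<1$, so $q_t$ decays exponentially.

### Step 3. Exponential stability

For states of finite energy, put $D(\rho,\rho')=|\rho\wedge\rho'|^{1/2}$. Since $\|\rho'-s\rho\|\ge|1-s|$, we have $\|\rho'-\rho\|\le2\|\rho'-s\rho\|$ for all real $s$. So (10) gives
$$\tfrac12\|\rho\|_U\|\rho-\rho'\|\le D^2\le2\|\rho\|_U\|\rho'\|_U,\qquad\|\rho-\rho'\|\le2D. \tag{12}$$

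If $\rho\le n\rho'$, then $Z_t^\rho\le(nZ_t^\rho Z_t^{\rho'})^{1/2}$. By (11) and (12),
$$\mathbb E_\rho\|\rho_t-\rho'_t\|\le2\sqrt n\,q_t\,D(\rho,\rho').$$
This proves part 1.

### Step 4. Exponential mixing

For Borel functions on the states of finite energy, set
$$[f]=\sup_{\rho\ne\rho'}\frac{|f(\rho)-f(\rho')|}{D(\rho,\rho')},\qquad\|f\|_w=\sup_\rho\frac{|f(\rho)|}{\|\rho\|_U^{1/2}}.$$
Below, $\kappa$ denotes constants depending only on $b$.

Split each of the weights $Z_t^\rho$ and $Z_t^{\rho'}$ into their minimum and a remainder. Use (11) for the minimum. For the remainders, use Cauchy–Schwarz and $\mathbb E|Z_t^\rho-Z_t^{\rho'}|\le\|\rho-\rho'\|$. This gives
$$|P_tf(\rho)-P_tf(\rho')|\le q_t[f]D(\rho,\rho')+\sqrt M\,\|f\|_w\|\rho-\rho'\|^{1/2}\big(\|\rho\|_U^{1/2}+\|\rho'\|_U^{1/2}\big). \tag{13}$$
By (12), it follows that
$$[P_tf]\le q_t[f]+\kappa\|f\|_w. \tag{14}$$

Now let $[f]\le1$ and $\nu(f)=0$. The mean energy under $\nu$ is at most $b$, so (12) gives $\|f\|_w\le\sqrt{2b}$. By (14), $[P_tf]\le\kappa$ for all $t$.

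Put $w_s(\rho)=\mathsf W_1(\delta_\rho P_s,\nu)\le2$. By Theorems 1 and 2, $w_s\to0$ pointwise. By (3), the convergence is uniform on each set of bounded energy. Hence
$$\varepsilon_s^2:=\sup_\rho\ w_s(\rho)\big(e^{-\gamma s}+b/\|\rho\|_U\big)\longrightarrow0.$$

Integrate (13) against an optimal coupling of $\delta_\rho P_s$ and $\nu$. By (L) and Cauchy–Schwarz,
$$\|P_{s+t}f\|_w\le\kappa(q_t+\varepsilon_s).$$
Applying (14) to $P_{s+t}f$ gives $[P_{s+2t}f]\le\kappa(q_t+\varepsilon_s)$. This is at most $1/2$ when $s$ and $t$ are large.

By iteration, $[P_tf]$ decays exponentially, and hence so does $\|P_tf\|_w$. By (12), every 1-Lipschitz function has $[f]\le2$. Kantorovich duality now gives part 2. ∎

## 7. Proof of Theorem 5

By [MR, proof of Theorem 7], $C=N^p$ satisfies their Hypothesis 1 for every integer $p\ge4$. So if $\psi\in\bigcap_p\operatorname{Dom}N^p$, then $V_t\psi$ is a continuous semimartingale in every space $\operatorname{Dom}N^p$.

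**The Lyapunov condition.** Let $\mathcal L A=G^*A+AG+\sum_kL_k^*AL_k$. For a bounded real function $f$, direct computation gives $\mathcal Lf(N)\le g_f(N)$ as forms on smooth vectors, where
$$\begin{aligned}
g_f(n)={}&|\alpha_1|^2n\,(f(n-1)-f(n))+|\alpha_2|^2(n+1)(f(n+1)-f(n))\\
&+|\alpha_4|^2n(n-1)(f(n-2)-f(n))+|\alpha_5|^2(n+1)(n+2)(f(n+2)-f(n))\\
&+|\beta_1|\big(\sqrt{n+1}\,|f(n+1)-f(n)|+\sqrt n\,|f(n)-f(n-1)|\big).
\end{aligned}$$
The last line bounds the off-diagonal entries produced by the drive.

Evaluate this expression at $f(n)=z^n$. In the two cases of the theorem, $z^{-n}g_f(n)$ equals, respectively,
$$(z^2-1)\big(|\alpha_5|^2-z^{-2}|\alpha_4|^2\big)n^2+O(n)$$
and
$$(z-1)\big(|\alpha_2|^2-z^{-1}|\alpha_1|^2\big)n+O(\sqrt n).$$
For $z>1$ close to $1$, we therefore have $g_f(n)\le b-z^n$ for some $b>0$.

Now truncate: put $f_j(n)=z^{\min(n,j)}$. Then $g_{f_j}(n)\le g_f(n)$ for $n\le j$, and $g_{f_j}(n)\le0$ for $n>j$.

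Set $U=z^N$ and take a unit vector $\psi\in\operatorname{Dom}U^{1/2}$. Apply Itô's formula to $\langle V_t\psi,f_j(N)V_t\psi\rangle$, and let $j\to\infty$ by monotone convergence. The function $e(t)=\mathbb E\|U^{1/2}V_t\psi\|^2$ satisfies
$$e(t)+\int_s^te(r)\,dr\le e(s)+b(t-s)\qquad(s\le t).$$
Hence $e(t)\le e^{-t}e(0)+b$. By linearity, (L) holds.

**Two observations.** First, vectors in $\operatorname{Dom}U^{1/2}$ are entire analytic vectors for every quadrature $q=\zeta a+\bar\zeta a^\dagger$. This follows from $\|q^n\psi\|\le(2|\zeta|)^n\|(N+n)^{n/2}\psi\|$.

Second, let $\varphi_t,\varphi'_t$ solve the linear equation from such vectors. Let $A$ be a polynomial in $a,a^\dagger$ with $\langle\varphi_t,A\varphi'_t\rangle\equiv0$. The martingale part of this process vanishes, and its integrands are continuous. Therefore:

- if the two noises are independent, the same identity holds for $L_k^*A$ and for $AL_k$;
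- if the two noises are equal, it holds for $L_k^*A+AL_k$.

Let $L$ be a nonzero operator among $L_1,L_2$.

**The stationary state is unique.** A stationary state exists by (T). Suppose $\sigma\ne\sigma'$ are both stationary. By Lemma 2 with $\Lambda=\Phi$, the normalised operators $(\sigma-\sigma')_\pm$ are orthogonal stationary states. Both have finite energy. So they have unit eigenvectors $\psi,\psi'\in\operatorname{Dom}U^{1/2}$ in their respective supports.

The solutions started from $\psi$ and $\psi'$ stay in these orthogonal supports. Drive them by independent noises. The second observation gives $\langle\psi,L^{*j}L^n\psi'\rangle=0$ for all $j,n$.

These monomials span all polynomials in $a,a^\dagger$. By analyticity, $\langle\psi,e^{iq}\psi'\rangle=0$ for every quadrature $q$. This contradicts the irreducibility of the Weyl operators. Thus (E) holds.

**There is no dark plane.** Otherwise $r\ge2$ in Theorem 1. The states $J_xq_1$ and $J_xq_2$ from Step 4 of its proof have mean $\sigma$, so they almost surely have finite energy. Hence there is a dark plane contained in $\operatorname{Dom}U^{1/2}$. Take an orthonormal basis $\psi,\psi'$ of this plane.

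Put $q=L+L^*$. The commutator $[L,L^*]$ is a scalar, and
$$L^*q^n+q^nL=q^{n+1}-n[L,L^*]q^{n-1}.$$
The second observation, with equal noises, gives $\langle\psi,q^n\psi'\rangle=0$ for all $n$ by induction. By analyticity, $\langle\psi,e^{isq}\psi'\rangle=0$ for all real $s$.

Represent $q$ as multiplication by the coordinate on $L^2(\mathbb R)$. The Fourier transform of $\bar\psi\psi'$ vanishes, so $\bar\psi\psi'=0$ almost everywhere. The same argument applied to $\psi\pm\psi'$ gives $|\psi|^2=|\psi'|^2$ almost everywhere. Together these force $\psi=0$, a contradiction.

Theorems 2 and 4 now give all the claims. ∎
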